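\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}

\title{On the topological content of $L^2$-cohomology:\\ a Hodge theorem for open manifolds with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be the interior of a compact, connected and oriented manifold with non-empty boundary, of dimension $m\geq 6$. We prove that:
\begin{itemize}
\item $M$ has a complete metric with finite dimensional $L^2$-cohomology if and only if every component of the boundary has signature zero.
\item In this case the unreduced $L^2$-cohomology can be made equal to $\im(H^*_c(M)\to H^*(M))$, its smallest possible value. The same holds for the groups $\ker(d_{max})/\im(d_{min})$ of an incomplete metric.
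\item In particular $\R^m$ has a complete metric whose Hodge Laplacian is invertible in every degree. So the zero-in-the-spectrum question has a negative answer already on $\R^m$.
\end{itemize}
The construction also gives, on every closed oriented manifold of dimension at least $6$, metrics of volume one whose first positive eigenvalue is arbitrarily large in all degrees at once.
\end{abstract}

\noindent\textbf{Keywords}: $L^2$-cohomology, Poincar\'e duality, Fredholm complexes, zero in the spectrum.

\noindent\textbf{Mathematics subject classification}: 58J10, 58A14, 58J50.

\section*{Introduction}

On a closed oriented riemannian manifold the de Rham complex has three basic properties. Its differential has closed range in $L^2$, its cohomology is a topological invariant, and the integral of the wedge product puts complementary degrees in duality. On an open manifold $(M,g)$ of dimension $m$ each of them can fail. The $L^2$-cohomology
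$$H^i_2(M,g)=\ker(d_{max,i})/\im(d_{max,i-1})$$
depends on $g$ and is often infinite dimensional. If $g$ is incomplete, the closed extensions $d_{min}$ and $d_{max}$ may differ, and duality then exchanges two different theories.

Bei \cite{B} recovers duality by means of the groups
$$H^i_{2,\mathfrak M}(M,g)=\ker(d_{max,i})/\im(d_{min,i-1}).$$
They are the cohomology of a self-dual Hilbert complex when $d_{min}$ has closed range. He observes that finite dimensional examples are hard to find, and he leaves their topological meaning for later study. This suggests two questions. Which open manifolds carry a finite dimensional $L^2$-cohomology that satisfies Poincar\'e duality without any choice of boundary conditions? And how much of that cohomology is imposed by the topology?

One restriction is well known \cite{An,SS,B2}. With real coefficients, put $H^i_!(M)=\im(H^i_c(M)\to H^i(M))$. For every metric this map factors as
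\begin{equation}\label{factor}
H^i_c(M)\longrightarrow H^i_{2,\mathfrak M}(M,g)\longrightarrow H^i_2(M,g)\longrightarrow H^i(M),
\end{equation}
so both $L^2$ groups have dimension at least $\dim H^i_!(M)$. Cylindrical ends realize $H^*_!(M)$ as a space of harmonic forms \cite{APS}, but the range of $d$ is then not closed and $H^*_2$ is infinite dimensional. Cones and cusps give closed range and $d_{min}=d_{max}$ if the boundary has no middle cohomology \cite{C2,Zu}. Their cohomology is an intersection cohomology, which is larger than $H^*_!(M)$. If there is middle cohomology, duality on a cone requires an ideal boundary condition \cite{C1}.

Our main result answers the first question for manifolds of finite topological type, and shows that the lower bound is attained. Throughout, $n=m-1$, and the signature of a manifold whose dimension is not divisible by $4$ is zero.

\begin{teo}\label{main}
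Let $M$ be the interior of a compact, connected, oriented manifold $\overline M$ with non-empty boundary, of dimension $m\geq6$. The following properties are equivalent:
\begin{enumerate}
\item Every component of $\partial\overline M$ has signature zero.
\item $M$ has a complete metric $g$ such that, for all $i$, the map $H^i_2(M,g)\to H^i(M)$ is an isomorphism onto $H^i_!(M)$.
\item $M$ has an incomplete metric $g$ with $H^i_{2,\mathfrak M}(M,g)\cong H^i_!(M)$ for all $i$.
\item $M$ has a metric $g$, complete or not, with $d_{min}=d_{max}$ and $\dim H^*_2(M,g)<\infty$.
\end{enumerate}
\end{teo}

The proof rests on a general construction, which realizes every rational self-dual condition at infinity by a metric. A graded subspace $L\subset H^*(N)$ is called \emph{Lagrangian} if it is its own orthogonal for the Poincar\'e pairing.

\begin{teo}\label{ends}
Let $N$ be a closed, connected, oriented manifold of dimension $n\geq5$, and let $L\subset H^*(N)$ be a Lagrangian defined over $\mathbb Q$. Then $N\times[0,\infty)$ has a complete metric for which the map from $L^2$-cohomology to $H^*(N)$ is an isomorphism onto $L$.
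\end{teo}

The hardest case is $1\notin L$, where the volume must be infinite. It requires the following result.

\begin{teo}\label{euclid}
For $m\geq6$ there is a smooth complete metric on $\R^m$ with $H^*_2=0$. Equivalently, zero is not in the spectrum of its Hodge Laplacian in any degree.
\end{teo}

The zero-in-the-spectrum question, in the form given by Lott \cite{Lo1}, asks whether zero lies in this spectrum for every complete manifold. Lott proved that it does for surfaces, and he studied topologically tame manifolds as a class where positive results could be hoped for. The counterexamples of Farber and Weinberger \cite{FW}, see also \cite{HRS}, are infinite coverings of closed non-aspherical manifolds. To our knowledge no contractible or topologically tame counterexample was known. A compact version of the construction gives:

\begin{teo}\label{large}
Every closed connected oriented manifold of dimension $m\geq6$ has metrics of volume one for which the smallest positive eigenvalue of the Hodge Laplacian, on forms of all degrees, is arbitrarily large.
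\end{teo}

This was known for functions \cite{CD} and, separately, for $p$-forms with $2\leq p\leq m-2$ \cite{GP}. The question for forms goes back to Tanno \cite{Ta}. To our knowledge it had remained open for $1$-forms.

We give no curvature bounds, and we do not treat the dimensions $3$, $4$ and $5$. Gromov's conjecture \cite{Gr} on uniformly contractible manifolds is not affected by Theorem \ref{euclid}.

Several tools come from earlier work. The reduction of an end to ordinary differential operators follows Lott \cite{Lo2}. Building a complex first and thickening it afterwards is the strategy of \cite{FW}. Maps acting hyperbolically on homology are used to produce spectral gaps, at the price of torsion, in \cite{AAGLZ,Zung}. Giving a very small weight to the complement of a domain is a method of \cite{CdV,Ja}, and anisotropic metrics around submanifolds are familiar from systolic geometry \cite{BK}. The signature obstruction is that of Cheeger \cite{C1} for cones. For complete metrics it is a form of Roe's partitioned index theorem \cite{Roe}.

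The first section collects general results on Hilbert complexes. The second proves Theorem \ref{euclid}, the third Theorem \ref{ends} and the fourth Theorem \ref{main}. The last section contains examples and applications, including Theorem \ref{large}.

\section{Hilbert complexes and $L^2$-cohomology}

We say that $C$ is a \emph{Poincar\'e constant} of a Hilbert complex if every exact element $\omega$ has a primitive of norm at most $C\|\omega\|$. Equivalently, the Laplacian has no spectrum in $(0,C^{-2})$. Such a constant exists if and only if the differential has closed range. This is the case when the cohomology is finite dimensional in positive degrees \cite{BL}.

A \emph{rough} metric is a measurable metric which is locally equivalent to a smooth one. We write $\Omega_2(M,g)$ for the domain of $d_{max}$, taken on the interior if $M$ has a boundary. We use the following standard facts.
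\begin{itemize}
\item[(A)] $\Omega_2$ is invariant under bi-Lipschitz changes of the metric. A cover by two open sets, with a partition of unity of bounded gradient, gives a Mayer--Vietoris sequence.
\item[(B)] If $M$ has no boundary and has a proper function with bounded gradient, then $d_{min}=d_{max}$, the Hodge star commutes with the Laplacian, and compactly supported elements are dense in the domain of $d+d^*$ \cite{Gaf}.
\item[(C)] Forms extend across a Lipschitz boundary by reflection, with local bounds on the graph norm. On a Lipschitz domain, the forms which are locally $L^2$ up to the boundary, together with their differentials, compute the real cohomology.
\item[(D)] Deleting a closed set which is a finite union of submanifolds of codimension at least two changes neither $d_{max}$ nor $d_{min}$. One sees this by multiplying test forms by logarithmic cut-off functions.
\end{itemize}

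\begin{lem}\label{circle}
Let $O(2)$ act smoothly on an oriented manifold $M$, with the reflections reversing the orientation. Let $g$ be an invariant rough metric as in (B), and suppose that the generator $X$ of $SO(2)$ satisfies $|X|\leq1$. If the subcomplex of $O(2)$-invariant forms has Poincar\'e constant $C\geq1$, so does $\Omega_2(M,g)$. If this subcomplex is exact, so is $\Omega_2(M,g)$.
\end{lem}

\begin{proof}
Complexify and decompose orthogonally under $SO(2)$. A closed form of weight $l\neq0$ satisfies $\omega=d(\iota_X\omega)/(il)$. These summands are therefore exact, with Poincar\'e constant $1$. The summand of weight zero splits into the forms which are even and odd under a reflection. The Hodge star exchanges the two parts and intertwines their Laplacians.
\end{proof}

The next lemma allows us to work with discontinuous metrics.

\begin{lem}\label{smooth}
Let $g$ be a rough metric on $M$ and $\tau$ a smooth proper function. Suppose that $g+d\tau^2$ has Poincar\'e constant $C$, and that either $M$ is closed or $H^*_2(M,g+d\tau^2)=0$. Then there is a smooth metric $g'$ such that $g'+d\tau^2$ has the same properties, with constant $C+1$. We can take $g'=g$ on a given closed set near which $g$ is smooth.
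\end{lem}

\begin{proof}
Let $\gamma$ be a rough metric with Poincar\'e constant $C$. Let $\gamma_\nu$ be uniformly equivalent to $\gamma$, equal to it outside a fixed compact set $K$, and convergent to it almost everywhere. We claim that the best Poincar\'e constants satisfy $\limsup C_\nu\leq C$.

Let $G:\im d\to(\ker d)^\perp$ be the inverse of $d$ for $\gamma$. Take exact forms $\omega_\nu$ with $\|\omega_\nu\|_\nu=1$. Along a subsequence, $\omega_\nu=\omega+\alpha_\nu$ with $\alpha_\nu\to0$ weakly. Then $\eta_\nu=G\alpha_\nu\to0$ weakly, and
\begin{equation}\label{split}
1=\|\omega\|^2+\|\alpha_\nu\|_\nu^2+o(1),\qquad
\|G\omega_\nu\|^2_\nu=\|G\omega\|^2+\|\eta_\nu\|^2_\nu+o(1).
\end{equation}
On a smooth compact domain, the Hodge decomposition of an auxiliary smooth metric and Rellich's theorem give $\eta_\nu=d\xi_\nu+\zeta_\nu$, with $\xi_\nu,\zeta_\nu\to0$ in $L^2$. If $\chi$ is a cut-off function supported in this domain, then $\eta_\nu\perp d(\chi\xi_\nu)$. Hence
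$$\langle\chi\eta_\nu,\eta_\nu\rangle=\langle\chi\zeta_\nu-d\chi\wedge\xi_\nu,\eta_\nu\rangle\longrightarrow0,$$
and $\eta_\nu\to0$ in $L^2_{loc}$. Now take $0\leq\chi\leq1$ with $\chi=1$ on $K$. We get
$$\|\eta_\nu\|=\mathrm{dist}(\eta_\nu,\ker d)\leq\|\chi\eta_\nu\|+C\|d((1-\chi)\eta_\nu)\|\leq C\|\alpha_\nu\|_\nu+o(1).$$
Since $\|\eta_\nu\|_\nu=\|\eta_\nu\|+o(1)$, the claim follows from \eqref{split}.

Now mollify $g$ successively in a locally finite family of charts which covers its non-smooth locus and avoids the given closed set. By the claim, the $j$-th step can be made to increase the Poincar\'e constant by less than $2^{-j}$. Each step is a bi-Lipschitz change. The metrics stabilize on compact sets to a smooth $g'$, which settles the closed case. In the exact case, the inequality $\|\omega\|\leq(C+1)\|(d+d^*)\omega\|$ holds at every step. It therefore holds in the limit for compactly supported $\omega$, and by (B) for all $\omega$ in the domain.
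\end{proof}

For $\mu\in\R$ let $\ell_\mu$ be the two-term complex given by $d/dt$ on $L^2((0,\infty),e^{\mu t}dt)$, with maximal domain. Integrating from $\infty$ shows that $\ell_\mu$ is exact if $\mu>0$. If $\mu<0$, then $H^0(\ell_\mu)=\R$, and integrating from $0$ shows that $H^1(\ell_\mu)=0$. Finally $H^0(\ell_0)=0$, while $\mathcal K:=H^1(\ell_0)$ is infinite dimensional.

\begin{lem}\label{adiabatic}
Let $g_t$, $t\geq0$, be a smooth family of metrics on a closed manifold $N$, with $|\dot g_t|_{g_t}$ bounded and with bounded Poincar\'e constants. Suppose that $H^*(N)$ has a homogeneous basis $(e_s)$ such that the harmonic representative of $\sum x_se_s$ has squared norm uniformly equivalent to $\sum e^{\mu_st}x_s^2$. Then $\Omega_2(N\times(0,\infty),dt^2+g_t)$ is quasi-isomorphic to $\bigoplus_s\ell_{\mu_s}\otimes e_s$.
\end{lem}

\begin{proof}
Let $i_t$ send a class to its harmonic representative, and let $p_t$ send a form to the class of its harmonic part. Let $h_t$ be the codifferential composed with the Green operator, so that $d_Nh+hd_N=1-ip$. These operators are uniformly bounded.

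The orthogonal projections $P_t$, $Q_t$ onto the fixed spaces $\ker d_N$, $\im d_N$ have bounded $t$-derivatives, because $\dot g_t$ is bounded. For any $s$ we have $h_t=(1-P_t)h_sQ_t$, $i_t=(1-Q_t)i_s$ and $p_t=p_sP_t$. Differentiating at $t=s$ shows that $h'$, $i'$ and $p'$ are uniformly bounded. It also shows that $i'$ takes exact values and that $p'$ vanishes on closed forms.

Write $(a,b)$ for $a+dt\wedge b$, so that $d(a,b)=(d_Na,a'-d_Nb)$. Put
$$I(x,y)=(ix,\,iy+hi'x),\qquad P(a,b)=(pa,\,pb+p'ha),\qquad H(a,b)=(ha,-hb).$$
By the last remarks, $I$ and $P$ are bounded chain maps for the differential $(x,y)\mapsto(0,x')$. We have $PI=1$ and
$$(dH+Hd+IP)(a,b)=\bigl(a,\ b+(h'+ip'h+hi'p)a\bigr).$$
The right hand side is a bounded unipotent chain map. So $IP$ is invertible on cohomology, and $I$ and $P$ are quasi-isomorphisms.
\end{proof}

\section{A metric on $\R^m$ without $L^2$-cohomology}

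We first build a $2$-complex with the real homology of a point and with no $\ell^2$-cohomology. Then we make $\R^m$ thick near this complex and very thin elsewhere. We need one known result.

\begin{prop}\label{tower}
There are $\kappa>0$, $D\geq2$ and a tower $K_1\leftarrow K_2\leftarrow\cdots$ of coverings of degree $D$ between finite connected simplicial $2$-complexes, such that the combinatorial Laplacian on the $1$-chains of each $K_j$ is at least $\kappa$.
\end{prop}

\begin{proof}
Take quotients of the building of $PGL_3(\mathbb Q_p)$, for a large prime $p$, by finite index subgroups of a torsion free cocompact lattice \cite{BH}. Garland's inequality \cite{Gar,BS} gives a uniform bound on cycles. Property (T) gives one on their orthogonal complement. A finitely generated linear group in characteristic zero is virtually residually a finite $D$-group for some prime $D$ \cite{We}, which provides the tower.
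\end{proof}

Let $G_j$ be the $1$-skeleton of $K_j$, let $G_0$ be a point, and let $p:G_{j+1}\to G_j$ be the projection. On the $1$-chains of $G_j$ put $A=\partial\partial^*$, where $\partial$ is the boundary map on the $2$-chains of $K_j$. The operator $A$ takes values in the cycles, and it is at least $\kappa$ on them.

Fix an integer $\nu$ with $1+\nu\kappa\geq2\sqrt D$. Define $\varphi:G_j\to G_j$ as follows. It fixes the vertices. It sends an oriented edge $e$ to the path which runs $\nu$ times around each triangle of $K_j$ containing $e$, in the direction of $e$, and then along $e$. These paths have bounded length, and $\varphi_*=1+\nu A$ on $1$-chains. So $\varphi$ is an isomorphism on real cohomology. Give $H^1(G_j)$ the quotient norm, which is dual to the norm on cycles. Then
\begin{equation}\label{contract}
T_j=p^*(\varphi^*)^{-1}:H^1(G_j)\to H^1(G_{j+1})\quad\text{satisfies}\quad\|T_j\|\leq\tfrac12 .
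\end{equation}

Let $G_j'$ be a second copy of $G_j$. For $j\geq1$ let $Q_j$ be the double mapping cylinder of
$$G_j\stackrel{\varphi}{\longrightarrow}G_j'\stackrel{p}{\longleftarrow}G_{j+1},$$
and let $Q_0$ be the cone on $G_1$, with vertex $G_0'$. Glue $Q_{j-1}$ to $Q_j$ along $G_j$. Put $U=\bigcup_jQ_j$ and $U_J=\bigcup_{j\leq J}Q_j$. The attaching words of the $2$-complex $U$ have bounded length, and each cell meets a bounded number of others.

\begin{lem}\label{complex}
$U$ and all the $U_J$ have the real homology of a point. The unreduced $\ell^2$-cohomology of $U$ is zero. That of the disjoint union $\bigsqcup_JU_J$ is zero in positive degrees.
\end{lem}

\begin{proof}
The first assertion holds because $Q_0$ is contractible and $G_j\to Q_j$ is an isomorphism on real homology.

By Proposition \ref{tower} the graphs $G_j$ have a uniform spectral gap. So the $\ell^2$-cohomology of their disjoint union is the Hilbert sum of their cohomologies. The retractions $Q_j\to G'_j$ are uniformly bounded homotopy equivalences. The Mayer--Vietoris sequence therefore expresses the $\ell^2$-cohomology of $U$ through the kernels and cokernels of the maps of Hilbert sums
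$$\bigoplus_{j\geq0}H^i(G'_j)\longrightarrow\bigoplus_{j\geq0}H^i(G_{j+1}),\qquad(y_j)\longmapsto(z_j)=(\varphi^*y_{j+1}-p^*y_j).$$

For $i=1$ make the bounded invertible substitution $x_j=\varphi^*y_j$. The map becomes $z_j=x_{j+1}-T_jx_j$, with $x_0=0$, and it is invertible by \eqref{contract}. For $i=0$ it is $z_j=y_{j+1}-y_j$, on real sequences with weights equivalent to $D^j$. Its bounded inverse is $y_j=-\sum_{l\geq j}z_l$.

For $U_J$ the sums are truncated at $J$. The same formulas give an inverse for $i=1$ and a right inverse for $i=0$, with bounds independent of $J$.
\end{proof}

Let $O(2)$ act on the last two coordinates of $\R^m$. The quotient $Y$ is a half-space of dimension $n\geq5$. With $r=|x|$ we write $Y\setminus\{0\}=S\times(0,\infty)$, where $S$ is a hemisphere. We call \emph{necks} the regions $2j\leq r\leq2j+1$, $j\geq1$.

\begin{lem}\label{thick}
There is a properly embedded $n$-manifold with boundary $W$ in the interior of $Y$, with a smooth metric $g_W$, such that:
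\begin{enumerate}
\item In the $j$-th neck $W$ is a product $V_j\times[2j,2j+1]$, and $|dr|_{g_W}$ is bounded on these products independently of $j$.
\item $W$ and $W\cap\{r\leq i\}$, for integers $i\geq2$, have the real homology of a point.
\item $H^*_2(W,g_W)=0$. The manifolds $W_J=W\cap\{r\leq2J+2\}$ have bounded Poincar\'e constants, and their volumes tend to infinity.
\end{enumerate}
\end{lem}

\begin{proof}
We use one handle for each cell of $U$. Let $V_j$ be a thickening of $G_j$ in the interior of $S$. The handles of $G_j$ form $V_j\times[2j-\frac14,2j+\frac54]$. Those of the remaining cells of $Q_j$ will lie in the slab $2j+1<r<2j+2$.

Embed the $0$- and $1$-handles first. We regard them as copies of fixed Euclidean handles, with attaching maps from a finite list. The attaching words of the $2$-cells can be represented by disjoint circles in the boundary, which has dimension at least $4$. A bounded number of strands passes over each handle. So we can let the circles cross the $1$-handles along segments from a finite list, and join these in each $0$-handle by one of finitely many systems of arcs.

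By general position, the complement in the slab of the handles already embedded is simply connected. As $n\geq5$, each circle bounds an embedded disc in this complement, and we thicken that disc to a $2$-handle. The induced framing lies in one of two classes, since $\pi_1SO(n-2)=\mathbb Z/2$. We represent it by a fixed framing along the segments and arcs, with at most one additional twist.

Thus the handles of $W$ are glued according to finitely many local models. Let $g_W$ be a smooth metric which is uniformly equivalent to the Euclidean one on each handle. It is not the metric induced from $Y$. Property 1 is clear, and property 2 follows from Lemma \ref{complex}.

The $L^2$-cohomology of $W$ is the $\ell^2$-cohomology of $U$, as in \cite{Do}. Indeed, filter $W$ by the index of the handles. The restriction maps are onto by (C). The relative complex in index $k$ is a Hilbert sum of uniformly equivalent copies of the complex of $(D^k,\partial D^k)\times D^{n-k}$. Its cohomology is therefore the space of $\ell^2$ cellular $k$-cochains, and the connecting maps are the cellular coboundaries.

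The same argument applies to $\bigsqcup W_J$. By Lemma \ref{complex} this manifold has no $L^2$-cohomology in positive degrees, so it has a Poincar\'e constant. This proves 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
Denote by $\widehat B$ the preimage in $\R^m$ of a set $B\subset Y$. Put $Y_1=W$ and $Y_i=W\cup\{r\leq i\}$ for $i\geq2$. Let $P_i$ be the closure of $Y_i\setminus Y_{i-1}$. Each $P_i$ is compact, and each $\widehat Y_i$ is a Lipschitz domain.

By Lemma \ref{thick}, $Y_i$ has the real homology of a point. The quotient of $\widehat Y_i$ by a reflection deformation retracts onto $Y_i$, so $H^*(\widehat Y_i)^{O(2)}=\R$. Let $R_i$ be the complex of invariant $L^2$ forms on $\widehat Y_i$, with $L^2$ differential, which vanish on $\widehat Y_{i-1}$. By (C) and averaging, $R_i$ is exact.

Let $\theta$ be the angle of rotation. Take as reference metric the Euclidean one for $r\leq2$, and $dr^2+g_{S^{m-1}}$ for $r>2$. Write it as $\gamma+f^2d\theta^2$, where $\gamma$ is a metric on $Y$ and $f\leq2$. Define an invariant rough metric by
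$$g=g_W+d\theta^2\ \text{ on }\widehat W,\qquad g=s_i^2\gamma+\rho_i^2f^2d\theta^2\ \text{ on }\widehat P_i,$$
where the constants $s_i>0$ and $0<\rho_i\leq\frac12$ are chosen below. An $O(2)$-invariant form has no $d\theta$ component. So the squared norm on $\widehat P_i$ of an invariant $k$-form is $\rho_is_i^{n-2k}$ times its squared norm in the reference metric.

We first choose $s_i$ so that $R_i$ has Poincar\'e constant $1$. This condition does not involve $\rho_i$. If $P_i$ lies in a neck we take $s_i=1$. There the metric and the domain are products in $r$, and a closed $\omega\in R_i$ has the primitive $\int_{i-1}^r\iota_{\partial_r}\omega\,dr\in R_i$, of norm at most $\|\omega\|$. For the other $i$ we take $s_i$ small, since the best Poincar\'e constant is finite and proportional to $s_i$.

Next fix equivariant extension operators $E_i$ from $\widehat Y_{i-1}$ to $\widehat Y_i$, as in (C). Choose $\rho_i$ inductively, so small that for invariant $\eta$
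\begin{equation}\label{extension}
\|E_i\eta\|_{\widehat P_i}+\|dE_i\eta\|_{\widehat P_i}\leq2^{-i}\bigl(\|\eta\|_{\widehat Y_{i-1}}+\|d\eta\|_{\widehat Y_{i-1}}\bigr).
\end{equation}

Let $\omega$ be a closed invariant $L^2$ form. In degree zero it vanishes, because the volume is infinite. In positive degree Lemma \ref{thick} gives an invariant $L^2$ primitive $\eta_1$ on $\widehat W$. Given a primitive $\eta_{i-1}$ on $\widehat Y_{i-1}$, the form $\omega-dE_i\eta_{i-1}$ is a closed element of $R_i$. Add its smallest primitive in $R_i$ to $E_i\eta_{i-1}$. This gives a primitive $\eta_i$ of $\omega$ on $\widehat Y_i$ which extends $\eta_{i-1}$. By \eqref{extension},
$$\|\eta_i\|^2\leq(1+3\cdot4^{-i})\|\eta_{i-1}\|^2+3\|\omega\|^2_{\widehat P_i}+3\cdot4^{-i}\|\omega\|^2 .$$
These norms stay bounded, so $\omega$ has an $L^2$ primitive on $\R^m$. Thus the invariant subcomplex is exact.

Let $\tau(r)$ be smooth and locally constant outside the necks, and let it increase by $1$ across each neck, with bounded derivative. Then $\tau$ is proper and $|d\tau|_g$ is bounded. Lemma \ref{circle} gives $H^*_2(\R^m,g)=0$. The metric $g+d\tau^2$ is equivalent to $g$, and Lemma \ref{smooth} gives a smooth complete metric with the same property.
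\end{proof}

We call the resulting riemannian manifold $E$. The interior of $\widehat W$ contains a uniform tubular neighbourhood of a proper ray, and the smoothing can be done away from it. After a bi-Lipschitz change we may therefore assume that $E$ contains a properly embedded Euclidean half-cylinder $D^n(\frac12)\times[0,\infty)$.

\section{Prescribing the $L^2$-cohomology of an end}

In this section $N$ is closed, connected and oriented, of dimension $n\geq5$.

\begin{lem}\label{cycles}
Let $\Theta\subset\bigoplus_{n/2\leq c<n}H^c(N)$ be a rational graded isotropic subspace. Then $\Theta$ has a basis which is Poincar\'e dual to disjoint, closed, connected, oriented submanifolds with trivial normal bundles.
\end{lem}

\begin{proof}
Every homogeneous $u\in\Theta$ has $u^2=0$. The rationalization of $S^c$ is $K(\mathbb Q,c)$ for odd $c$, and the fibre of the squaring map for even $c$. It is also a telescope of spheres \cite{Su}. So, if $u$ is rational, a non-zero multiple of $u$ is pulled back by a map $N\to S^c$. A regular fibre of this map is a framed submanifold. We make it connected by surgeries along arcs.

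Do this for a basis of $\Theta$. By general position the submanifolds are disjoint, except in dimension $n/2$, where their intersection numbers vanish. Two opposite points of $Z_a\cap Z_b$ are removed by a surgery on $Z_a$ along an arc of $Z_b$ which avoids the other intersection points. All these surgeries respect orientations, so the normal framings extend over them.
\end{proof}

Let $Z_a$ be the submanifolds of Lemma \ref{cycles}, possibly together with one more which is a point. Their homology classes are linearly independent. Fix disjoint tubes $Z_a\times D^c(3)$, where $k=\dim Z_a$ and $c=n-k\geq3$ depend on $a$. In this section $r$ is the radius in $D^c(3)$. Fix a metric $g_0$ on $N$ which equals $g_{Z_a}+g_{Eucl}$ on each tube.

Let $\psi(r)$ be smooth and non-increasing, equal to $1$ for $r\leq\frac12$ and to $0$ for $r\geq1$. Put $g_t=g_0$ outside the tubes, and on them
\begin{equation}\label{family}
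g_t=\alpha^2g_{Z_a}+\beta^2g_{Eucl},\qquad\alpha=e^{-2t\psi},\qquad\beta=e^{-(2k-1)t\psi/c}.
\end{equation}
Note that $\beta\leq e^{t/n}$, and that $\beta\leq1$ unless $k=0$.

Let $\sigma$ be the volume form of $S^{c-1}$ with total mass one. Put $\theta_a=\vartheta(r)dr\wedge\sigma$, where $\vartheta$ has integral one and support in $(\frac14,\frac12)$. This is a Thom form of $Z_a$, and its periods on all the $Z_b$ vanish. Choose a graded decomposition
$$H^*(N)=H_-\oplus H_\circ\oplus H_+,$$
where $H_-$ is spanned by the $[\theta_a]$, and $H_-\oplus H_\circ$ consists of the classes with zero period on every $Z_a$. Below, $C$ denotes constants independent of $t\geq0$.

\begin{lem}\label{amplify}
The metric $g_t$ has Poincar\'e constant $Ce^{t/n}$. The harmonic representative of $x_-+x_\circ+x_+$ has squared norm uniformly equivalent to $e^{-t}|x_-|^2+|x_\circ|^2+e^t|x_+|^2$.
\end{lem}

\begin{proof}
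\emph{Step 1.} We show that a closed form $\omega$ with $\|\omega\|_t\leq1$ can be written as
\begin{equation}\label{normal}
\omega=d\xi+\omega'+\sum_ay_a\theta_a,\qquad\|\xi\|_t\leq Ce^{t/n},\quad|y_a|\leq Ce^{t/2},\quad\|\omega'\|_t\leq C,
\end{equation}
where $\omega'$ is, for $r<2$, the pull-back of a harmonic form of $Z_a$.

Work in one tube. By (D) we may ignore the set $r=0$. At each fixed $r$ apply the Hodge homotopies of $Z_a$ and of $S^{c-1}$. Their norms are at most $C\alpha$ and $C\beta r$. We obtain
$$\omega=d\xi_1+u+\sum_ev_e(r)\,dr\wedge e,$$
where $\|\xi_1\|_t\leq Ce^{t/n}$ and $\xi_1$ has norm at most $C$ on $r\geq1$. Here $e$ runs over the forms $x$ and $x\wedge\sigma$, with $x$ in a homogeneous orthogonal basis of harmonic forms of $Z_a$ containing $1$. The terms after $d\xi_1$ are orthogonal components of $\omega$. The form $u$ is a combination of the $e$, and its coefficients are constant because $d\omega=0$. It does not involve $\sigma$, which is not $L^2$ near $r=0$.

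Let $w_e(r)dr$ and $\widetilde w_e(r)dr$ be the densities of the squared norms of $e$ and of $dr\wedge e$. Then $w_e=\beta^2\widetilde w_e$. If $x$ has degree $j$, we have, up to constant factors,
$$w_x=r^{c-1}e^{(1-4(k-j))t\psi},\qquad\widetilde w_{x\wedge\sigma}=r^{1-c}e^{(4j-1)t\psi}.$$
Put $y=\int_0^1v_\sigma dr$. By the Cauchy--Schwarz inequality $|y|\leq Ce^{t/2}$, while $\|\theta_a\|_t\leq Ce^{-t/2}$. Subtract $y\theta_a$, so that now $\int_0^1v_\sigma dr=0$. Define $F_e(r)=\int_{r_e}^rv_e$, with the following base points:
\begin{center}
\begin{tabular}{c|c|c|c|c}
$e$&$x$, $j<k$&$x$, $j=k$&$x\wedge\sigma$, $j>0$&$\sigma$\\ \hline
$r_e$&$1$&$1/2$&$0$&$0$ or $1$
\end{tabular}
\end{center}
In the last case both choices give the same function. We use $0$ for $r\leq\frac12$ and $1$ for $r\geq\frac12$.

In each case the displayed weight is, up to a bounded factor, non-increasing as one moves away from $r_e$. So $w_e(r)\leq Ce^{2t/n}\widetilde w_e(s)$ for $s$ between $r_e$ and $r$. The Cauchy--Schwarz inequality gives $\|F_ee\|_t\leq Ce^{t/n}$. If $r\geq1$, then $\widetilde w_e\geq1/C$ between $r_e$ and $r$, and hence $|F_e(r)|\leq C$.

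Let $\chi(r)$ equal $1$ for $r\leq2$ and $0$ near $r=3$. The sum over the tubes of the forms $\chi(\xi_1+\sum F_ee)$ is the form $\xi$ required in \eqref{normal}.

\emph{Step 2.} Call a form \emph{standard} if, on each $Z_a\times D^c(1)$, it is the pull-back of a harmonic form of $Z_a$. The formula for $w_x$ gives, for standard $\zeta$,
\begin{equation}\label{standard}
\|\zeta\|_t^2\leq C\Bigl(\|\zeta\|_0^2+e^t\sum_a\Bigl|\int_{Z_a}\zeta\Bigr|^2\Bigr).
\end{equation}
For $\omega'$ the reverse inequality also holds, because $\omega'$ is still a pull-back on $1<r<2$, where $g_t=g_0$. A form which is closed for $r<2$ can be made standard by adding an exact form, with a bound in the $g_0$ norm. To do so, write it there as a harmonic pull-back plus $d\zeta_1$, and cut off $\zeta_1$.

In particular every class has a standard representative. The upper bound on the norm of a class now follows from \eqref{standard} and from $\|\theta_a\|_t\leq Ce^{-t/2}$. The lower bound follows from \eqref{normal}. Indeed $[\omega']$ is bounded, the periods of $\omega'$ on the $Z_a$ are $O(e^{-t/2})$, and $y_a=O(e^{t/2})$.

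\emph{Step 3.} Suppose that $\omega$ is exact. Then $\sum y_a[\theta_a]=-[\omega']$, so $|y_a|\leq C$ by linear independence. Let $\theta'_a$ be defined like $\theta_a$, but with support in $2<r<3$. Then $\theta_a-\theta'_a=d(F(r)\sigma)$, with $F$ supported in $(\frac14,3)$. Since $w_\sigma=\beta^2r^{1-c}e^{-t\psi}\leq C$ there, this primitive has bounded norm.

It remains to treat the exact form $\omega''=\omega'+\sum y_a\theta'_a$. For $r<2$ it is an exact pull-back of a harmonic form, so it vanishes there. Moreover $\|\omega''\|_0\leq C$. Take a primitive $\eta$ with $\|\eta\|_0\leq C$ and make it standard. The classes $[Z_a]$ are independent, so we can subtract a bounded combination of fixed closed standard forms to get $\int_{Z_a}\eta=0$ for all $a$. Now \eqref{standard} gives $\|\eta\|_t\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ends}]
Apply Lemma \ref{cycles} to $\Theta=\bigoplus_{n/2\leq c<n}L^c$. Include a point among the $Z_a$ if and only if $1\notin L$. Let $\mathcal E$ be $N\times[0,\infty)$ with the complete metric
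$$dt^2+e^{-2t/n}g_t .$$
By Lemma \ref{amplify} the rescaled family satisfies the hypotheses of Lemma \ref{adiabatic}. The rescaling multiplies squared norms in degree $i$ by $e^{(2i/n-1)t}$. The exponents $\mu$ are therefore
$$-2k/n\ \text{ on }H_-^{n-k},\qquad 2i/n-1\ \text{ on }H^i_\circ,\qquad 2k/n\ \text{ on }H^k_+ .$$
We have $H_\circ^{n/2}=0$, because $L$ is Lagrangian. For the same reason $H^i_\circ=L^i$ when $0<i<n/2$. So for $0<i<n$ no exponent vanishes, and the classes with negative exponent span $L^i$. If $1\in L$, the exponents in degrees $0$ and $n$ are $-1$ and $1$, and Lemma \ref{adiabatic} proves the theorem.

Suppose now that $1\notin L$, so that $L^0=0$ and $L^n=H^n(N)$. The exponents in degrees $0$ and $n$ vanish, and Lemma \ref{adiabatic} gives
$$H^0_2(\mathcal E)=H^n_2(\mathcal E)=0,\qquad H^1_2(\mathcal E)=L^1\oplus\mathcal K,\qquad H^{n+1}_2(\mathcal E)=\mathcal K,$$
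and $H^i_2(\mathcal E)=L^i$ for $1<i<n$. In degree one, $\mathcal K$ is represented by the forms $v(t)dt$. In degree $n+1$ it is detected by integration over $N$. We remove both copies of $\mathcal K$ by gluing in the manifold $E$ of Section 2.

By \eqref{family} with $k=0$, the end $\mathcal E$ contains the Euclidean half-cylinder $D^n(\frac12)\times[0,\infty)$, and so does $E$. Let $T$ be $D^n(\frac14)\times[2,\infty)$ with its corner rounded. Let $\mathcal E'$ and $E'$ be the complements of the interior of $T$ in $\mathcal E$ and in $E$, and put
$$\mathcal F=\mathcal E'\cup_{\partial T}E' .$$
A bi-Lipschitz change along the seam makes the metric smooth, and it is complete. Proper rays in $\R^m$ are unknotted \cite{CKS}. So $E'$, like $T$, is a closed half-space, and $\mathcal F$ is diffeomorphic to $N\times[0,\infty)$ relative to $N\times[0,1]$.

For $B=T$ or $B=E'$ let $H^*_0(B)$ be the cohomology of the forms in $\Omega_2$ which vanish outside $B$. The seam has a uniform collar, so (C) gives the long exact sequences of the pairs used below. The Hodge homotopy of the disc reduces the two complexes of $T$ to those of a ray. Thus $H^*_2(T)$ is $\mathcal K$, in degree one. The group $H^*_0(T)$ is concentrated in degree $n+1$, where it is the cokernel of $d/dt$ with a Dirichlet condition. Integration over the disc maps it onto $\mathcal K$ with a one dimensional kernel.

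The sequence
$$\cdots\to H^i_0(T)\to H^i_2(\mathcal E)\to H^i_2(\mathcal E')\to H^{i+1}_0(T)\to\cdots$$
now gives $H^i_2(\mathcal E')=H^i_2(\mathcal E)$ for $i<n$, $H^n_2(\mathcal E')=\R$ and $H^{n+1}_2(\mathcal E')=0$. The group in degree $n$ maps onto $H^n(N)$. To see this, take an $n$-form of integral one supported near the centre of the disc, pull it back to $\mathcal E$ and restrict it to $\mathcal E'$, where it has compact support.

Since $H^*_2(E)=0$, the connecting map $H^{i}_2(T)\to H^{i+1}_0(E')$ is an isomorphism. Hence $H^*_0(E')$ is $\mathcal K$, in degree two. Finally consider
$$\cdots\to H^i_0(E')\to H^i_2(\mathcal F)\to H^i_2(\mathcal E')\to H^{i+1}_0(E')\to\cdots.$$
Represent a class of $\mathcal K\subset H^1_2(\mathcal E')$ by $v(t)dt$, with $v=0$ for $t\leq4$. Extend it into $E'$ as $v(t)dt$ times a cut-off function of the distance from the seam. The same extension computes the connecting map $H^1_2(T)\to H^2_0(E')$ in $E$. So $H^1_2(\mathcal E')\to H^2_0(E')$ restricts to an isomorphism on $\mathcal K$. Its kernel is then a complement of $\mathcal K$, and it maps isomorphically onto $L^1$. It follows that $H^i_2(\mathcal F)\to H^i(N)$ is an isomorphism onto $L^i$ in every degree.
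\end{proof}

\section{Poincar\'e duality and the signature of the ends}

\begin{proof}[Proof of Theorem \ref{main}]
$1)\Rightarrow2)$. The image $J$ of $H^*(M)$ in $H^*(\partial\overline M)$ is Lagrangian. A unimodular symmetric form of signature zero is hyperbolic over $\mathbb Q$. So the rational cohomology of each boundary component has a homogeneous basis made of mutually orthogonal hyperbolic pairs $(e,f)$.

Choose a maximal isotropic set $\Sigma$ of these basis vectors whose span $L$ meets $J$ trivially. Suppose that neither member of some pair $(e,f)$ lies in $\Sigma$. By maximality there are $l,l'\in L$ with $e-l\in J$ and $f-l'\in J$. Then $0=\langle e-l,f-l'\rangle=\langle e,f\rangle$, a contradiction. Thus $L$ is a sum of rational Lagrangians of the components, and $L\oplus J=H^*(\partial\overline M)$.

Put on each end the metric of Theorem \ref{ends}, and extend it over $M$. The Mayer--Vietoris sequence reads
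$$H^{i-1}(M)\oplus L^{i-1}\to H^{i-1}(\partial\overline M)\to H^i_2(M,g)\to H^i(M)\oplus L^i\to H^i(\partial\overline M).$$
The first map is onto. The kernel of the last one is $\ker(H^i(M)\to H^i(\partial\overline M))=H^i_!(M)$.

$2)\Rightarrow3)$. Delete a smoothly and properly embedded closed ray. This does not change the diffeomorphism type of $M$, as one sees by pushing the endpoint of the ray to infinity. The metric becomes incomplete. By (B) and (D) we still have $d_{min}=d_{max}$, with the same cohomology.

$3)\Rightarrow4)$. Counting dimensions in \eqref{factor} shows that $H^i_c(M)\to H^i_{2,\mathfrak M}(M,g)$ is onto and that $H^i_{2,\mathfrak M}(M,g)\to H^i(M)$ is injective. The first fact gives $\ker d_{max}=\ker d_{min}$, and the second gives $\im d_{max}=\im d_{min}$. Hence $d_{min}=d_{max}$.

$4)\Rightarrow1)$. Let $n=2k$ with $k$ even. Push a boundary component $N$ into $M$. Write $M=M_+\cup M_-$, with $M_+\cap M_-=N\times(-1,1)$ relatively compact. Let $V_\pm\subset H^k(N)$ be the image of $H^k_2(M_\pm)$. Let $\chi$ be a function supported in $M_+$ and equal to $1$ outside $M_-$.

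If $\omega$ and $\eta$ are closed $L^2$ forms of degree $k$ on $M_+$, the equality $d_{min}=d_{max}$ gives
$$0=\int_Md(\chi\omega\wedge\chi\eta)=\pm\langle[\omega],[\eta]\rangle_N .$$
So $V_+$ is isotropic, and likewise $V_-$.

By the Mayer--Vietoris sequence, $H^k_2(M)$ has image $V_+\cap V_-$ in $H^k(N)$, and the connecting map $u\mapsto[d\chi\wedge u]\in H^{k+1}_2(M)$ has kernel $V_++V_-$. These two maps are transposes of each other, up to sign. The pairing between $H^k_2(M)$ and $H^{k+1}_2(M)$ is perfect, because $d_{min}=d_{max}$ has closed range. Hence $V_++V_-=(V_+\cap V_-)^\perp$, and $\dim V_++\dim V_-=\dim H^k(N)$. Both spaces are therefore Lagrangian, and $N$ has signature zero.
\end{proof}

\section{Some examples and applications}

Theorem \ref{main} and \eqref{factor} determine which tame manifolds admit a complete metric without zero in the spectrum.

\begin{cor}
Let $M$ be as in Theorem \ref{main}. It has a complete metric whose Hodge Laplacian is invertible in every degree if and only if $H^*_!(M)=0$ and every component of $\partial\overline M$ has signature zero.
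\end{cor}

For $m\geq6$ these conditions hold for the interior of every compact contractible manifold, and of every smooth compact domain of $\R^m$. They hold for $N\times\R$, with $N$ closed, connected and oriented, exactly when $N$ has signature zero. On $\mathbb{CP}^4\times\R$, by contrast, every complete metric has infinite dimensional $L^2$-cohomology.

The next corollary concerns the groups and the signature $\sigma_{2,\mathfrak M}$ of \cite{B}. It shows that, above the bound \eqref{factor}, they are not determined by the manifold, even in the Fredholm case.

\begin{cor}
Let $M$ satisfy the conditions of Theorem \ref{main}. For $2\leq i\leq m-2$ let $b_i=b_{m-i}\geq\dim H^i_!(M)$ be integers, with $b_{m/2}-\dim H_!^{m/2}(M)$ even if $m$ is even. Then $M$ has an incomplete metric with $d_{min}=d_{max}$ and finite dimensional cohomology, such that $\dim H^i_{2,\mathfrak M}(M,g)=b_i$ for these $i$. If $4$ divides $m$ and the $b_i$ are left free, then $\sigma_{2,\mathfrak M}(M,g)$ takes every integer value on metrics of this kind.
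\end{cor}

\begin{proof}
Let $M'$ be a connected sum of $M$ with manifolds $S^j\times S^{m-j}$, $2\leq j\leq m-2$. For the second assertion use copies of $\pm\mathbb{CP}^{m/2}$ instead. Then $H^*_!(M')$ is the sum of $H^*_!(M)$ and of the cohomology of the summands in degrees $0<i<m$. Give $M'$ the complete metric of Theorem \ref{main}. Its $L^2$ classes have compactly supported representatives, so the $L^2$ pairing is the topological one.

Each summand has a spine of codimension at least two, whose complement is a ball. Delete these spines, together with disjoint rays joining them to infinity, and one further proper ray. What remains is incomplete and diffeomorphic to $M$. By (D) it has the same Hilbert complex as $M'$.
\end{proof}

We conclude with the application to closed manifolds.

\begin{proof}[Proof of Theorem \ref{large}]
First consider $S^m=\R^m\cup\{\infty\}$. Repeat the proof of Theorem \ref{euclid} with $W_J$ in place of $W$, and with a single thin piece, the complement of $\widehat W_J$. The relative complex is exact, because $W_J$ and the disc $S^m/O(2)$ have the real homology of a point. By Lemma \ref{thick} and \eqref{extension}, the invariant subcomplex has a Poincar\'e constant independent of $J$. Lemmas \ref{circle} and \ref{smooth}, with $\tau=0$, give smooth spheres $S_J$ with bounded Poincar\'e constants and $\vol(S_J)\to\infty$. We may assume that they all contain one fixed riemannian ball $B$.

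Let $N$ be the given manifold. Form $N\#S_J$ inside $B$, with a fixed metric on the part $N'=N\#B$. Let $\omega$ be an exact form. It has a controlled primitive on $N'$. After cutting off this primitive and subtracting its differential, we may assume that $\omega$ vanishes on $N\#B'$, for a fixed smaller ball $B'$.

Then $\omega$ extends by zero to a closed form on $S_J$. This form is exact, since in top degree its integral is zero. Take a controlled primitive $\eta$ on $S_J$. It is closed on $B'$. If $\eta$ has positive degree, we subtract a controlled exact form so that it vanishes near the place of the connected sum, and we extend it by zero. If $\eta$ is a function, it is constant on $B'$, and we extend it by that constant.

So the manifolds $N\#S_J\cong N$ have bounded Poincar\'e constants and volumes tending to infinity. Rescaling them to volume one proves the theorem.
\end{proof}

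\end{document}
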